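\documentclass{article}
\usepackage{amsmath, amsthm, amssymb}

\def\Q{{\mathbb Q}}
\def\M{{\mathbb M}}
\def\U{{\mathbb U}}
\def\cube{{\mathcal Q}}
\def\lwow{L_{\omega_1,\omega}}
\def\hanf{\beth_{\omega_1}}
\def\tp{\mathrm{tp}}
\def\rk{\mathrm{rk}}
\def\restr{\upharpoonright}
\def\pf{\noindent{\bf Proof:} }
\def\done{\hspace{3mm}$\Box$\medskip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{\Large RANK FUNCTIONS AND CATEGORICITY TRANSFER FROM THE HANF NUMBER OF $\lwow$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We define a rank for Galois types in Ehrenfeucht--Mostowski models, viewed as models with a group action, and show that it has a quasi-unique extension property. Using it, we prove in ZFC that a sentence of $\lwow$ categorical in a single cardinal $\mu\geq\hanf$ is categorical in every beth fixed point of countable cofinality. By the eventual categoricity theorem, it is then categorical in all sufficiently large cardinals. No amalgamation or tameness is assumed.
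\end{abstract}

\section{\large\textnormal{INTRODUCTION}}

Much of nonelementary model theory has grown out of attempts to extend Morley's categoricity theorem beyond first-order logic. The oldest test question is Shelah's conjecture \cite{sh87} that a sentence of $\lwow$ categorical in some cardinal $\geq\hanf$ is categorical in all of them. Here $\hanf$ is the Hanf number of the logic: a model of that size guarantees Ehrenfeucht--Mostowski models of every size. It does not obviously guarantee anything else, and in particular it provides no monster model.

Most transfer theorems make up for this with additional hypotheses. Shelah \cite{sh87} assumes categoricity in every $\aleph_n$ and a weak form of GCH. Makkai and Shelah \cite{ms}, Kolman and Shelah \cite{ks}, and Shelah and Vasey \cite{sv} use large cardinals. Grossberg and VanDieren \cite{gv} assume tameness and amalgamation, and start from a successor. Vasey \cite{vasey} reaches the Hanf number for abstract elementary classes (AECs), assuming amalgamation and the weak GCH.

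Recently OpenAI \cite{oai} proved in ZFC that every AEC categorical in unboundedly many cardinals is categorical on a tail. It follows that categoricity transfers from above some threshold, but the argument gives no bound on that threshold, and \cite{oai} leaves the question of $\hanf$ open. For general AECs a transfer at the Hanf number was announced in \cite{esp}, but \cite{oaich} gives a counterexample under CH.

We show here that, for $\lwow$, one categoricity cardinal $\mu\geq\hanf$ is enough to force categoricity on a tail (Theorem~\ref{main} and Corollary~\ref{tail}). This is the hypothesis of Shelah's conjecture, with no extra assumption. Our conclusion is weaker than the conjectured one, since we do not show that the tail begins at $\hanf$.

The method comes from Lieberman \cite{lieb}, who treats Galois types over small domains as formulas, ranks types in the resulting topology, and shows that a small enlargement of the domain makes a rank-preserving extension unique. He uses this to transfer stability in tame classes with amalgamation. We apply it to Ehrenfeucht--Mostowski blueprints, for which we prove amalgamation, and then use descent in rank to pull models into an arbitrary large model. Our small domains are finite, so the rank is also close to Shelah's rank for atomic classes \cite{sh87}.

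\section{\large\textnormal{PRELIMINARIES}}

Fix a sentence $\psi$ of $\lwow$, in a countable language, that is categorical in $\mu\geq\hanf$. Fix also a countable fragment containing $\psi$. A {\it model} is a model of $\psi$, an {\it embedding} preserves the formulas of the fragment, and $M\leq N$ means that the inclusion is an embedding. A pointwise limit of embeddings is again an embedding. Tuples are finite. A {\it dense} order has no endpoints, and $A\cdot B$ is the sum of $B$ copies of $A$.

Let $\Gamma=\mathrm{Aut}(\Q,<)$. The letter $G$ denotes a finite power $\Gamma^m$, whose factors act on disjoint copies $\Q_1,\dots,\Q_m$ of $\Q$. An action of $G$ has {\it finite supports} if each element is fixed by the pointwise stabilizer of a finite set of rationals. Each element then has a least support.

\begin{defn}
A {\it $G$-order} is a linear order with an order-preserving action of $G$ with finite supports. A {\it $G$-model} is a model with a nontrivial action of $G$ by automorphisms, with finite supports. Embeddings and inclusions of these are understood to be equivariant.
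\end{defn}

A $G$-model $M$ can be evaluated at dense orders $J=(J_1,\dots,J_m)$. The elements of $M[J]$ are the {\it instances} $a(s)$, where $a\in M$ and $s$ maps the support of $a$ increasingly into $J$; we identify $(\gamma a)(s)$ with $a(s\gamma)$. The orbit of $a$ is the {\it label} of the instance, and the range of $s$ is its support. The structure $M[J]$ is a directed union of copies of $M$, so it is a model, and it is functorial in $M$ and $J$. For $G=\Gamma$ it has size at least $|J|$. A group acting on the $J_k$ acts on $M[J]$. Orders are evaluated in the same way.

A {\it substitution} is a tuple $P$ of dense $G$-orders $P_k\supseteq\Q_k$. Thus $M\leq M[P]$, and $M[P][P']=M[P[P']]$. Substitutions will do the work that ultrapowers do in \cite{ks}.

Extensions $O_t$ of an order $O$, indexed by a linear order, have a canonical amalgam: order the new points by their cuts in $O$, then by $t$, then as in $O_t$. So $G$-orders amalgamate. Only countably many $G$-orders have finitely many orbits. Hence there is a countable {\it rich} substitution: one in which every extension with finitely many orbits, of a suborder of $P_k$ with finitely many orbits, embeds into $P_k$ over that suborder.

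Besides the Erd\H{o}s--Rado theorem, we need two classical results. We call either half of the first {\it extraction}.

\begin{fact}[Morley \cite{morley}]
(1) Suppose that a sentence of $\lwow$ has, for each $\alpha<\omega_1$, a model in which a linearly ordered predicate $I$ has a well-ordered subset of size $\beth_\alpha$. Then it has a countable model on which $\Gamma$ acts by automorphisms with finite supports, and in which $I$ contains an equivariant copy of $\Q$.

(2) Let $\mathfrak A$ have Skolem functions in a language of size $\nu$, and let $I\subseteq\mathfrak A$ have size at least $\beth_{(2^\nu)^+}(\theta)$. There is a structure generated by distinct indiscernibles indexed by $\Q$ such that, for each $n$, the type of their increasing $n$-tuples is that of all increasing $n$-tuples from some sequence of length $\theta$ in $I$. It omits every type omitted by $\mathfrak A$.
\end{fact}

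By (1) there is a countable $\Gamma$-model $F$. For countable $M$, the relation between $J$ and $M[J]$ is expressible in $\lwow$, so extraction turns $M[J]$ into $M[O]$ for some $\Gamma$-order $O$.

\begin{fact}[Shelah's revised GCH \cite{sh460}]\label{rgch}
If $\kappa<\mu$ is a singular strong limit cardinal, there are $\kappa_0<\kappa$ and a family of at most $\mu$ subsets of $\mu$, each of size $<\kappa$, such that every subset of $\mu$ of size $<\kappa$ is covered by at most $\kappa_0$ of them.
\end{fact}

Reversing embeddings on short tuples is an idea from \cite[Chapter IV]{shbook} and \cite{oai}. Fact~\ref{rgch} lets us do it with a single categoricity cardinal.

\begin{prop}[Finite Retraction]\label{retract}
Let $M\leq N$ be countable $G$-models and $a$ a tuple in $M$. There are a countable substitution $P$ and an embedding $r:N\to M[P]$ with $ra=a$. Moreover, $N$ embeds into $F[O]$ for some countable $G$-order $O$.
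\end{prop}

\pf Call a subset $c$ of a model $V$ of size $\mu$ {\it reversible} if every extension of $V$ of size $\mu$ embeds into $V$ over $c$. This property passes to subsets of $c$ and to extensions of $V$ of size $\mu$.

Every $c$ of infinite size $\nu<\hanf$ becomes reversible in some extension. Otherwise there is a chain $V_i$, $i<(2^{2^\nu})^+$, in which no later model embeds into an earlier one over $c$. Identify each $V_i$ with $F[J]$, where $J$ is an ordered field of size $\mu$. Record the labels and supports of the elements of $c$, the order type of the union $S$ of these supports, and whether each cut of $S$ contains $0$, $1$ or more points of $J$. There are at most $2^{2^\nu}$ records. Every open interval of $J$ is isomorphic to $J$, so two models with the same record embed into each other over $c$. This is a contradiction.

Let $\nu<\hanf$ be infinite and put $\kappa=\beth_\omega(\nu)$. Build an $\omega$-chain of models $V_k$ of size $\mu$, with increasing families $\mathcal P_k$ on $V_k$ as in Fact~\ref{rgch}, closed under finite unions, so that all members of $\mathcal P_k$ are reversible in $V_{k+1}$. By categoricity, the union shows that in any model of size $\mu$ each set of size $<\kappa$ is covered by $\kappa_0$ sets whose finite unions are reversible.

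Suppose $G=\Gamma$, and apply this to $M[J]$ with $J=\Q\cdot\mu$. By Erd\H{o}s--Rado there is a well-ordered $I\subseteq J$ of size $\nu$ such that the instances of $a$ on $I$ lie in finitely many of the covering sets. So some embedding $N[J]\to M[J]$ fixes all these instances. As $\nu$ was arbitrary, extraction gives $P$ and $r$. Extraction from an isomorphism $N[J]\to F[J]$ gives the last assertion.

For general $G$, let $M^\delta$ be $M$ with the diagonal action of $\Gamma$, and let $\Delta=\Q_1+\dots+\Q_m$. Then $M\leq M^\delta[\Delta]$. The $G$-orbit of $a$ splits into finitely many diagonal orbits. Take $N^\delta\to M^\delta[O]$ fixing all of them, evaluate at $\Delta$, and restrict to $N$. The target is $M[P]$, where $P_k=O[\Delta]$. The last assertion is reduced in the same way.\done

\begin{defn}
Tuples $a\in M$ and $b\in N$ in countable $G$-models have the same {\it (Galois) type}, $\tp(a)=\tp(b)$, if there are embeddings of $M$ and $N$ into a common $G$-model that identify $a$ with $b$. In uncountable $G$-models, types are computed in countable submodels. A $G$-model is {\it full} if, for each of its tuples $a$, every type of a pair whose second coordinate has type $\tp(a)$ is $\tp(b,a)$ for some $b$ in the model.
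\end{defn}

By Proposition~\ref{retract} and amalgamation of orders, having the same type is an equivalence relation. The type of a tuple in $M[O]$ depends only on the elements of $M$ involved and on the suborder generated by its support. So there are only countably many types. Evaluating an amalgam shows that {\it corresponding instances of tuples of the same type have the same type}; we call this {\it substitution invariance}.

If $P$ is rich then $M[P]$ is full. Indeed, any type over a tuple is realized in some $M[P[P']]$, and richness moves the realization into $M[P]$. Directed unions of full models are full. A type-preserving map defined on a $G$-model is an embedding. By back and forth, every finite type-preserving map between countable full $G$-models extends to an isomorphism. We write $\M_m$ for the countable full $\Gamma^m$-model, and $\M$ for $\M_1$.

Following \cite{lieb}, we regard the type $\varphi$ of a pair $(b,a)$ as a {\it formula} $\varphi(x,a)$. A {\it type over} a set $D$ is a coherent choice of a formula over each tuple from $D$. The space $S(D)$ of these has the topology generated by formulas. If $D$ is countable, then $S(D)$ is Polish, and each of its points is realized over some copy of $D$ in the countable full model.

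We also need to recognize types inside ordinary models. Let $M$ be a $\Gamma$-model. An {\it array} in $M[J]$ is a function from the increasing $n$-tuples of an infinite well-order $I$ to tuples in $M[J]$; its {\it length} is $|I|$. A family of arrays on $I$ is {\it uniform} if, for finite $w\subseteq I$, the labels of the entries indexed within $w$ and the order pattern of their supports depend only on $|w|$. Erd\H{o}s--Rado produces uniform subarrays. A uniform array $y$ determines a $\Gamma$-order $O$ and a tuple $\bar y\in M[O]$, supported by $\{1,\dots,n\}$, whose translates have the same labels and patterns. The {\it type of $y$} is $\tp(\bar y)$.

\begin{lemma}\label{arrays}
There is an uncountable regular $\chi<\hanf$ with the following property. Let $y$ and $y'$ be uniform arrays on $I$, in $M[J]$ and $M'[J']$ respectively, with $|I|,|J|,|J'|\geq\chi$. If embeddings of $M[J]$ and $M'[J']$ into a common model identify $y$ with $y'$, then $y$ and $y'$ have the same type.
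\end{lemma}

\pf We may take $M$ and $M'$ to be submodels of $\M$. The labels and patterns of $y$ and $y'$ then range over a countable set. If no $\chi$ works, one choice of them, with different types, occurs in counterexamples of sizes cofinal in $\hanf$. Extract from these, including injections of $I$ into $J$ and $J'$ so that the actions are nontrivial. The result is an amalgam of $\Gamma$-models identifying $\bar y$ with $\bar y'$, a contradiction.\done

\section{\large\textnormal{RANKS FOR GALOIS TYPES}}

To rank types we must first know that there are few of them.

\begin{thm}\label{stable}
Every type over a countable $G$-model $M$ is realized in $M[P]$ for some countable substitution $P$. In particular, $S(M)$ is countable.
\end{thm}

\pf Let $G=\Gamma$, and suppose that $b\in N\geq M$ is a counterexample. Applying a rich substitution to $M$ and $N$, we may assume that $M$ is full. Build a continuous chain $(M_\delta)_{\delta<\omega_1}$ of countable full models, with $b_\delta\in M_{\delta+1}$ realizing a copy of this type over $M_\delta$. Let $M^*$ be the union.

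Put $\theta=\beth_{\omega\cdot3}(\chi)$ and $J=\Q\cdot\mu$, and fix $I\subseteq J$ of order type $\theta$. We identify each tuple of $M^*$ with the array of its instances on $I$. Let $J'=U\cdot(\mu+1)$, where $U$ is a $\theta^+$-saturated dense order of size $2^\theta$. Then $J'$ is $\theta^+$-saturated and has size $\mu$. By categoricity there are isomorphisms
$$e:M^*[J]\to\M[J],\qquad e':M^*[J]\to\M[J'].$$
We use $e$ to show that the types of the $b_\delta$ converge, and $e'$ to realize their limit.

Shrink $I$ to size $\beth_{\omega\cdot2}(\chi)$ so that the families $(eb_\delta)_\delta$ and $(e'b_\delta)_\delta$ are uniform. By Fodor's lemma there is a stationary $S\subseteq\omega_1$ on which their labels and individual patterns are constant, and on which each point of the support of $eb_\delta(\bar i)$ is constant or increasing in $\delta$. It is enough to arrange this for one $\bar i$, by uniformity.

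Given a tuple $a\in M^*$, pass to a subset of $I$ of size $\chi$ on which $ea$ and the $eb_\delta$ are jointly uniform. The pattern of $(ea,eb_\delta)$ is decided by finitely many comparisons of fixed points with monotone sequences, so it is eventually constant on $S$. By Lemma~\ref{arrays}, so is $\tp(b_\delta,a)$. This defines a type $d$ over $M^*$. For all $\delta\in S$ in some club, $b_\delta$ realizes $d\restr M_\delta$.

Let $\mathcal U$ be an ultrafilter containing the tails of $S$. Consider the order type of the support of the array $e'b_\delta$ over the supports of all the arrays $e'a$, $a\in M^*$. By saturation, the $\mathcal U$-limit of these order types is realized in $J'$. This gives an array $b^*$ in $\M[J']$, with the same labels as the $e'b_\delta$. On a subset of $I$ of size $\beth_\omega(\chi)$, the array $e'^{-1}b^*$ is uniform jointly with the inclusion of $I$ in $J$. It therefore determines a tuple $\bar b\in M^*[P]$, for a countable substitution $P$.

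Given $a$, shrink $I$ again to make $e'a$, $b^*$ and the $e'b_\delta$ jointly uniform. Then $(b^*,e'a)$ has the pattern of $(e'b_\delta,e'a)$ for $\mathcal U$-almost all $\delta$. By Lemma~\ref{arrays}, $\bar b$ realizes $d$. But $\bar b\in M_\delta[P]$ for all large $\delta$, which contradicts the choice of the $b_\delta$.

For general $G$, apply this over $M^\delta$ to representatives of the diagonal orbits in the $G$-orbit of $b$, and evaluate at $\Delta$. Finally, a realization in $M[P]$ involves only finitely many orbits of $M$ and $P$, so $S(M)$ is countable.\done

Substitutions can be iterated along any linear order $I$. For finite $I$ let $M[P^I]=M[P]\cdots[P]$, with $|I|$ factors. This is functorial in $I$, and for infinite $I$ we take the direct limit. For $b\in M[P]$ and $t\in I$, let $b_t$ be the copy of $b$ in $M[P^{\{t\}}]\leq M[P^I]$.

\begin{prop}[Symmetry]\label{sym}
If $a\in M[P]$ and $b\in M[P']$, then $(a,b)$ has the same type over $M$ in $M[P][P']$ as in $M[P'][P]$.
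\end{prop}

\pf We may assume that $M$ and $P=P'$ are countable. If the claim fails, the type of $(a_s,b_t)$ over $M$ determines whether $s<t$. The $a_s$, for irrational $s$, then have distinct types over the countable model $M[P^{\Q}]$. This contradicts Theorem~\ref{stable}.\done

Suppose that $b\in M[P]$ consists of instances of $a\in M$, and let $N\geq M$. We call $\tp(b/N)$, computed in $N[P]$, the {\it free extension} of $\tp(b/M)$.

This depends only on $\tp(b/M)$. To see it, assume that $M$ and $N$ are countable, and let $n\in N$. By substitution invariance, $\tp(b,n)$ is determined by $\tp(a,n)$. So by Proposition~\ref{retract} we may replace $n$ with a tuple of instances, in some $M[P']$, of a tuple $n_0\in M$; this can be done for two given realizations at once. By symmetry and substitution invariance, $\tp(b,n)$ is then determined by $\tp(b,n_0)$.

\begin{defn}
For countable full $M$, the countable Polish space $S(M)$ is scattered, and $\rk(p)$ is the Cantor--Bendixson rank of $p$ in it. If $p$ is realized by instances of a tuple $a$ in an arbitrary $G$-model, $\rk(p)$ is the rank of the type of the same instances over a countable full model containing $a$.
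\end{defn}

Any two such full models are isomorphic over $a$, and free extensions are well defined. So the rank is well defined, and it is preserved by free extension.

\begin{prop}[Quasi-unique Extension]\label{quasi}
Let $p$ be a type over any $G$-model $M$. Then $p$ is realized by instances of a tuple $a\in M$, which can be chosen so that the formula $\varphi(x,a)\in p$ has the following property. For every $G$-model $N$ and every $a'\in N$ of type $\tp(a)$, the type over $N$ of the corresponding instances of $a'$ has rank $\rk(p)$, and every other type over $N$ containing $\varphi(x,a')$ has smaller rank.
\end{prop}

We call such a formula {\it isolating, of rank $\rk(p)$}. In particular, every extension of $p$ other than the free one has smaller rank.

\medskip
\pf First let $M$ and $N$ be countable, and let $P$ be rich. The free extension of $p$ to $M[P]$ contains a formula $\varphi'(x,c)$ that isolates it among the types of at least its rank. Choose $a\in M$ so that $c$ and some realization of $p$ consist of instances of $a$. We may assume that $c$ includes $a$.

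Suppose $q\in S(N)$ contains $\varphi(x,a')$. By symmetry and substitution invariance, the free extension of $q$ to $N[P]$ contains $\varphi'(x,c')$, where $c'$ corresponds to $c$. An isomorphism $M[P]\to N[P]$ taking $c$ to $c'$ now gives the claim.

If $M$ is uncountable, choose a countable $M_0\leq M$ that minimizes $\rk(p\restr M_0)$. By the countable case, $p\restr M_1$ is the free extension of $p\restr M_0$ for every countable $M_1$ with $M_0\leq M_1\leq M$. So $p$ is realized by instances of a tuple in $M_0$. The rest follows by restriction to countable submodels.\done

We say that $b$ is {\it free from $D$ over $M$} if $\tp(b/M\cup D)$ is a restriction of a free extension of $\tp(b/M)$. For tuples $b$ and $c$, this says that $(c,b)$ has the type over $M$ of $(c',b')\in M[P][P']$, where $c'\in M[P]$ and $b'\in M[P']$ realize their types. So the relation is symmetric.

Call a countable set $D$ {\it good} if $S(D)$ is countable. The next argument is from \cite{sh87}.

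\begin{lemma}\label{good}
Let $N$ be a countable full $G$-model containing a good set $D$ and a tuple $b$. Every type over $D\cup b$ extends to a type over $N$.
\end{lemma}

\pf Adding a tuple to a good set keeps it good, and isolated types over a good set are dense. So we can build $M_0=D\cup b\cup c_0\cup c_1\cup\cdots$ inside $N$, with each $c_k$ of isolated type over what precedes it, so that every formula over $M_0$ is realized in $M_0$. Then $M_0$ is a full submodel.

Realize the given type over a copy of $D\cup b$ in a full model. By isolation, this copy extends to a copy of $M_0$. So the type extends to $M_0$, and then freely to $N$.\done

Let $C$ be a copy of $\Q$ with trivial action. The {\it shift} $M^{+k}$ is the substitution of $\Q_k+C$ for $\Q_k$. For $G=\Gamma$ we write $M^+$.

\begin{prop}[Shifts]\label{shift}
Let $M$ be a countable full $G$-model.
\begin{enumerate}
\item $M^{+k}$ is full. If $m>1$, then $M$ remains full when one factor of $G$ is forgotten.
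\item $M^{+k}$ realizes every type over $M\cup b$, for every tuple $b\in M^{+k}$.
\item $M^{+k}\cong M^{+l}$ over $M$, for all $k$ and $l$.
\end{enumerate}
\end{prop}

\pf (1) A formula over $a\in M^{+k}$ is realized by some $b\in M^{+k}[P]$. Choose $c\in C$ below all the points of $C$ that occur in $a$ and $b$.

For $t\in\Q_k$, let $P^t_l$ be $P_l$ evaluated with $\{s\in\Q_k:s<t\}$ in place of $\Q_k$; when $l=k$, append $\{s\in\Q_k:s\geq t\}$. Let $P'_l$ be a dense extension of the canonical amalgam of the $P^t_l$ over $\Q_l$. Then $P'$ is a substitution. After shifting it, the part with $t=c$ contains $P_l$ for $l\neq k$, and contains $P_k+\{s\in C:s>c\}$.

We may therefore regard $b$ as a tuple of $M[P']^{+k}$. So $a$ and $b$ consist of instances of some $a_0\in M$ and $b_0\in M[P']$. Realize $\tp(b_0/a_0)$ in $M$ and take the corresponding instances.

For the second assertion, a substitution for the smaller group is also one for $G$, and equality of $G$-types implies equality of types for the smaller group.

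(2) First let $p\in S(M)$ be realized by $b\in M[P]$. Let $M'=M[P^{\Q_k}]$, where $G$ also acts on the exponent. For $c\in C$, the model $M[P^{\Q_k+\{c\}}]$ sits inside both $M'^{+k}$ and $M'[P]$, and in the latter $b_c$ corresponds to $b$. So the free extension of $p$ to $M'$ is realized in $M'^{+k}$. The same is then true with a countable full $M''\geq M'$ in place of $M'$. An isomorphism $M''\to M$ fixing a tuple of which $b$ consists of instances carries that free extension to $p$. Hence $p$ is realized in $M^{+k}$.

Now $M^{+k}$ is the union of the full models $M_j$ obtained by using only $\{s\in C:s>-j\}$, and $M_j^{+k}\leq M_{j+1}$. A type over $M\cup b$ extends to some $M_j$ by Lemma~\ref{good}, and so it is realized in $M_{j+1}$.

(3) This follows from (2) by back and forth over $M$.\done

By (2), every countable extension of a countable full $M$ embeds into $M^{+k}$ over $M$. Applying a rich substitution first, we obtain:

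\begin{cor}\label{ctbleap}
If $M\leq N$ are countable $G$-models, then $N$ embeds over $M$ into some $M[P]$. In particular, countable $G$-models have amalgamation.
\end{cor}

\section{\large\textnormal{STABILITY OVER UNIONS AND AMALGAMATION}}

As in \cite{sh87}, amalgamation in larger cardinals will follow from countability of the type spaces over finite unions of models. For a linear order $X$, put
$$H(X)=\M[\Q+C\cdot X].$$
This is a full $\Gamma$-model, and $H(X_1)\cap H(X_2)=H(X_1\cap X_2)$ for $X_1,X_2\subseteq X$. We first show that the ordering of $X$ is irrelevant. The extension argument in the proof is Moore's argument for simplicial groups \cite{moore}.

\begin{lemma}\label{flasque}
Let $\pi:X\to X'$ be any bijection of linear orders that is the identity on a common suborder $Y$. There is an isomorphism $H(X)\to H(X')$ that fixes $H(Y)$ and maps $H(S)$ onto $H(\pi S)$ for all $S\subseteq X$.
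\end{lemma}

\pf Number the factors of $\Gamma^{n+1}$ from $0$ to $n$. Let $\cube_n$ be $\M_{n+1}$ shifted in the factors $1,\dots,n$, regarded as a $\Gamma$-model through factor $0$. Its {\it face} $\partial_k$ is obtained by omitting the $k$th shift.

Uniqueness of $\M_{n+1}$ shows that automorphisms of $\cube_n$ induce all permutations of the faces. By Proposition~\ref{shift}(1), $\partial_k$ together with its intersections with the other faces is a copy of $\cube_{n-1}$. Take an isomorphism $\M_{n+1}^{+k}\to\M_{n+1}^{+0}$ over $\M_{n+1}$, and apply the remaining shifts to it. This gives
$$\cube_n\cong(\partial_k)^+\mbox{ over }\partial_k,\qquad\mbox{with }\partial_l\mbox{ corresponding to }(\partial_k\cap\partial_l)^+\mbox{ for }l\neq k.\eqno(*)$$
If $u$ is finite with least element $x$, then $H(u)=H(u\setminus\{x\})^+$. So by induction $H(u)$, with the faces $H(u\setminus\{z\})$ for $z\in u$, is a copy of $\cube_{|u|}$.

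Next, any permutation $\sigma$ of $\bigcup_k\partial_k$ that is an automorphism on each face extends to $\cube_n$. Suppose that $\sigma$ is the identity on $\partial_1,\dots,\partial_{k-1}$. By $(*)$, the map $(\sigma\restr\partial_k)^+$ is an automorphism of $\cube_n$ that preserves the faces and agrees with $\sigma$ on $\partial_1,\dots,\partial_k$. Divide $\sigma$ by it and continue.

Now define the isomorphisms $H(u)\to H(\pi u)$ by induction on $|u|$, using the identity when $u\subseteq Y$.\done

Let $X\subseteq X'$ and $T=X'\setminus X$. By the lemma we may identify $H(X')$ with $H(T+X)=H(X)[\Q+C\cdot T]$. This has two consequences.

First, if $T$ is a single point, then $H(X')\cong H(X)^+$ over $H(X)$. This model realizes every type over $H(X)$, since each is a free extension from a countable full submodel.

Second, every automorphism $g$ of $H(X)$ has a {\it lift} $g[\Q+C\cdot T]$ to $H(X')$. For $S\subseteq X$, each element of $H(S\cup T)$ is an instance of an element of $H(S)$, and the lift fixes the former whenever $g$ fixes the latter.

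\begin{thm}\label{unions}
If $X_0,\dots,X_n$ are countable subsets of a linear order, then $\Sigma=\bigcup_{k\leq n}H(X_k)$ is good.
\end{thm}

\pf We use induction on $n$; the case $n=0$ is Theorem~\ref{stable}. Let $X$ be countable and contain the $X_k$ together with infinitely many other points. It suffices to show that every type-preserving $f:\Sigma\to\M$ extends to an embedding of $H(X)$ into an extension of $\M$. For then every type over $\Sigma$ extends to $H(X)$.

\medskip
Step 1: normalization. The set $D=\bigcup_{k<n}H(X_k)$ is good. By Lemma~\ref{good} and the first consequence above, $H(X)$ realizes every type over $D\cup b$, for $b\in H(X)$. So we may assume that $f$ maps into $H(X)$ and fixes $D$. For the same reason, the restriction of $f$ to $D$ and finitely many further elements extends to an automorphism of $H(X)$. Hence $f$ is a pointwise limit of products $h_0h_1\cdots h_l$, where the automorphisms $h_l$ satisfy:
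\begin{quote}
$(\dagger)$ each $h_l$ fixes $H(X_k)$ pointwise for $k<n$, and each element of $H(X_n)$ is fixed by all but finitely many $h_l$.
\end{quote}

Step 2: replication. Suppose that a sequence $(h_l)$ satisfies $(\dagger)$, with $X$ now of any size. Let $j<n$ and let $I$ be an ordinal. Form $X'$ by replacing each point of $X\setminus X_j$ with a copy of the lexicographic order $I\times2$, and let $X'_k$ be the preimage of $X_k$. For each $t\in I\times2$ there is a copy $X^t\supseteq X_j$ of $X$ in $X'$. Call $t$ {\it even} or {\it odd} according as its second coordinate is $0$ or $1$.

We claim that there are automorphisms $h'_l$ of $H(X')$ satisfying $(\dagger)$, which act as $h_l$ on $H(X^t)$ for even $t$ and as the identity for odd $t$. Add the copies one at a time, taking unions at limits. Suppose that $g_l$ has been defined on $H(Y)$, where $Y$ is the union of $X_j$ and the earlier copies. Let $k_l$ be the prescribed map on $H(X^t)$. Both fix $H(X_j)=H(Y\cap X^t)$. So in $H(Y\cup X^t)$ the lift of $g_l$ fixes $H(X^t)$, and the lift of $k_l$ fixes $H(Y)$. Both sequences of lifts satisfy $(\dagger)$, and their products are the required extensions.

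Do this for $j=0,\dots,n-1$ in turn. The resulting order $X^I$ consists of the pairs $(x,s)$, ordered lexicographically, where $s$ assigns an element of $I\times2$ to each $k<n$ with $x\notin X_k$. Let $X^I_k$ consist of the pairs with $x\in X_k$. The limit of the products of the new automorphisms is a map $f^I$ from $\bigcup_{k\leq n}H(X^I_k)$ to $H(X^I)$. It is an embedding on $H(X^I_n)$ and the identity on $H(X^I_k)$ for $k<n$. Moreover:
\begin{enumerate}
\item[(a)] On the copy of $\Sigma$ given by even values $t_0,\dots,t_{n-1}$, the map $f^I$ is the copy of $f$.
\item[(b)] If $t_j$ is odd and $t_{j+1},\dots,t_{n-1}$ are even, then $f^I$ is the identity on the elements supported by pairs $(x,s)$ with $s(k)=t_k$ whenever $k\geq j$ and $s(k)$ is defined.
\end{enum erate}

Step 3: extraction. This works for every $I$. By extraction we obtain $f^O$ with the same properties, where $O\supseteq\Q$ is a countable $\Gamma$-order and $f^O$ also commutes with the action on $O$. Evaluate $O$ at $\Q_0+\dots+\Q_{n-1}$ to get $O'$, and put $W=H(X^{O'})$. This is a model for $\Gamma\times\Gamma^n$; we number the new factors from $0$ to $n-1$. Let $X^*$ consist of the pairs with $s(k)\in\Q_k\times2$ for all $k$ in the domain of $s$. Define $X^*_k$ accordingly, and let $f^*:\bigcup_kH(X_k^*)\to W$ be the resulting map.

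Fix $i_k\in\Q_k$ for each $k<n$. For $j\leq n$, let $Y^j$ consist of the pairs in $X^*$ with $s(k)=(i_k,0)$ whenever $k\geq j$ and $s(k)$ is defined. Put
$$Z^j=H(Y^j),\qquad\Sigma^j=\bigcup_{k\geq j}H(Y^j\cap X_k^*),\qquad G_j=\Gamma\times\Gamma^j.$$

Step 4: descent. We show, for $j=n,\dots,0$, that $f^*\restr\Sigma^j$ extends to a $G_j$-embedding of $Z^j$ into a countable $G_j$-model extending $W$. By (a), the case $j=0$ is what we want. The case $j=n$ is Corollary~\ref{ctbleap}, since $\Sigma^n$ is a model.

Suppose that $\tau:Z^{j+1}\to V\geq W$ is given. By Corollary~\ref{ctbleap} there is a $G_{j+1}$-embedding $r:V\to Z^{j+1}[P]$ with $r\tau$ the identity. The target has the form $\M[P_*+C\cdot Y^{j+1}[P]]$, where $P_*$ is the order substituted in the first factor.

Let $E$ be the set of points of $Y^{j+1}[P]$ fixed by factor $j$. The model $N=H(Y^j\cap X^*_j)$ is fixed by that factor, so $r[N]\subseteq\M[P_*+C\cdot E]$. Obtain $\tilde Y^j$ from $Y^j$ by changing the value $(i_j,0)$ to $(i_j,1)$. Each changed point lies outside $E$ and is adjacent to its image. So this change is an isomorphism of $G_j$-orders $E\cup Y^j\to E\cup\tilde Y^j$ over $E$.

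By amalgamation, the induced map of models extends to a $G_j$-embedding $\pi$ of $Z^{j+1}[P]$ into some extension. Let $\sigma:Z^j\to H(\tilde Y^j)\leq W$ be the map induced by the same change. We claim that $\pi rf^*=r\sigma$ on $\Sigma^j$.

On $N$ this holds because $f^*$ and $\sigma$ fix $N$, and $\pi$ fixes $r[N]$. For any other $a\in\Sigma^j$, both $a$ and $\sigma a$ lie in $\Sigma^{j+1}$, where $rf^*$ is the identity. Also $f^*\sigma a=\sigma a$, by (b). So
$$\pi rf^*a=\pi a=\sigma a=rf^*\sigma a=r\sigma a.$$
After identifying $W$ with $\pi r[W]$, the embedding $r\sigma$ is the required extension.\done

Let $\Lambda$ be an uncountable regular cardinal. A $\Gamma$-model of size $\Lambda$ is {\it saturated} if it is full and realizes every type over each full submodel of smaller size. By the remarks after Lemma~\ref{flasque}, $H(\Lambda)$ is saturated. Every $M$ of size at most $\Lambda$ has a saturated extension $M[P]$ of size $\Lambda$: apply a rich substitution, and then shift $\Lambda$ times.

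\begin{lemma}\label{extend}
Let $U$ be saturated of size $\Lambda$, let $X_1,\dots,X_n,Y\subseteq\Lambda$ have size $<\Lambda$, and let $a\in H(\Lambda)$ be a tuple. Put $\Sigma=\bigcup_kH(X_k)$. Every type-preserving $f:\Sigma\cup a\to U$ extends to a type-preserving map of $\Sigma\cup H(Y)\cup a$ into $U$.
\end{lemma}

\pf We use induction on $|Y|$, for all $n$ at once. If $Y$ is uncountable, filter it by smaller sets, and at each step add the previous set to the list of the $X_k$.

If $Y$ is countable, it is enough to extend $f$ to one more element $b$. Let $p=f(\tp(b/\Sigma\cup a))$, and let $M\leq U$ be full, of size $<\Lambda$, and contain the range of $f$. Take a countable elementary submodel $\mathcal C$ of a large fragment of the universe, containing all these objects.

The set $\Sigma\cap\mathcal C$ is good by Theorem~\ref{unions}. So by Lemma~\ref{good}, the restriction of $p$ to $\mathcal C$ extends to a type over $M\cap\mathcal C$. It is therefore realized by some $b'\in(M\cap\mathcal C)^+\subseteq M^+\cap\mathcal C$. By elementarity, $b'$ realizes all of $p$. Finally, $U$ realizes $\tp(b'/M)$.\done

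\begin{thm}\label{monster}
Let $U$ be saturated of size $\Lambda$. Then $U\cong H(\Lambda)$, and every $\Gamma$-model of size at most $\Lambda$ embeds into $U$. If $M\leq U$, $|M|^+<\Lambda$, and $a\in U$ is a tuple, then every type-preserving map $M\cup a\to U$ extends to an automorphism of $U$.
\end{thm}

\pf Every type-preserving $f:H(X)\cup a\to U$ with $|X|<\Lambda$ extends to an isomorphism $H(\Lambda)\to U$, by back and forth. The forward steps are Lemma~\ref{extend}. For a backward step, suppose the domain is $H(X)$ and $c\in U$. Realize $f^{-1}(\tp(c/f[H(X)]))$ in $H(X\cup\{x\})$, send the realization to $c$, and apply Lemma~\ref{extend}.

This proves the first two assertions. It also proves the third when $M$ is a copy of some $H(X)$.

In general, identify $U$ with $H(\Lambda)$, and let $H(X)$, of size $|M|$, contain the domain and range of the given map $f$. Choose $P$ so that $M[P]$ is saturated of size $|M|^+$. Then $M[P]\cong H(|M|^+)$. By the case already proved, we may assume that $H(X)[P]\leq U$. The map induced by $f$ on $M[P]\cup a$ preserves types, by substitution invariance, and so it extends to an automorphism.\done

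Taking $U=M[P]$, we see that Corollary~\ref{ctbleap} holds for $\Gamma$-models $M\leq N$ of any size, with $|P|\leq|N|^{++}$.

\section{\large\textnormal{TRANSFER RESULTS}}

It remains to pass from $\Gamma$-models to ordinary models. Fix $\lambda=\beth_\lambda$ of cofinality $\omega$, and call a set {\it small} if it has size $<\lambda$. Put
$$L=C\cdot\lambda^+,\qquad\U=H(\lambda^+)=\M[\Q+L],\qquad R=\M[L].$$
Then $R$ is the set of $\Gamma$-fixed elements of $\U$. {\it Automorphism} now means automorphism of the $\Gamma$-model $\U$. These preserve $R$. We use Theorem~\ref{monster} without further comment.

\begin{lemma}\label{pin}
Let $W\leq R$, let $e:W\to R$ be an embedding, and let $A\subseteq W$ be small and infinite, with $|W|\geq\beth_{(2^{|A|})^+}$. Then $e\restr A$ extends to an automorphism.
\end{lemma}

\pf Let $L_0\subseteq L$ be a dense order of size $|A|$ that supports $A\cup e[A]$. Extract indiscernibles from $W$ in the structure $(R,L,W,e)$, with constants for $L_0$. This gives a $\Gamma$-order $L'\supseteq L_0$, a $\Gamma$-model $W'\leq\M[L']$ containing $A$, and an equivariant embedding $W'\to\M[L']$ extending $e\restr A$. Embed $\M[\Q+L']$ into $\U$ over $\M[\Q+L_0]$. The embedding of $W'$ then extends to an automorphism.\done

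\begin{cor}\label{embed}
Every model $N$ of size $\lambda$ embeds into $R$.
\end{cor}

\pf Write $N$ as the union of a chain of small models $N_k$, with $|N_{k+1}|\geq\beth_{(2^{|N_k|})^+}$. By extraction from $N$, each $N_k$ lies in the fixed part of a small $\Gamma$-model. So there are embeddings $e_k:N_k\to R$. By Lemma~\ref{pin}, we can successively adjust them by automorphisms so that $e_{k+1}$ agrees with $e_k$ on $N_{k-1}$. Take the pointwise limit.\done

Fix $N\leq R$ of size $\lambda$. We want to embed a given small $W\leq R$ into $N$. To do so, we rank the elements of $W$ by their distance from $N$, and repeatedly move $W$ so as to lower the ranks.

From now on, arrays take values in $R$ and are indexed by small regular cardinals $\geq\chi$. Let $y$ be a uniform array. Each point in the support of $y(\bar i)$ is constant, increasing or decreasing along sequences of successive tuples $\bar i$. So its comparison with a given point of $L$ is constant on a tail of the index set. These eventual values define a $\Gamma$-order $O\supseteq L$, which we enlarge to be dense, and a tuple
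$$\bar y\in\M[O]\leq\U_y,\qquad\mbox{where }\U_y=\M[\Q+O]\geq\U.$$
For $c\in R$, the array $(c,y)$ is uniform on a tail, and its type there is $\tp(c,\bar y)$. By Lemma~\ref{arrays}, an automorphism that fixes the entries of $y$ does not change this type.

\begin{lemma}\label{limit}
Let $\Psi\leq\U$ be a small $\Gamma$-model containing the entries of a uniform array $y$, and let $c\in R$ be a tuple. The free extension of $\tp(c/\Psi)$ to $\U_y$ contains $\tp(c/\bar y)$.
\end{lemma}

\pf Let $c^*\in\Psi[P]$ realize $\tp(c/\Psi)$, with $P$ rich. In $\U_y[P]$ it realizes the free extension. Choose a small dense $L_0\subseteq L$ of size at least $\chi$ that supports $\Psi$. Then $c^*\in\M[P^\Gamma+L_0]$, where $P^\Gamma$ is the dense order of fixed points of $P$. On a tail, the array $(c^*,y)$ in this model has type $\tp(c^*,\bar y)$.

Embed $\M[P+L_0]$ into $\U$ over $\Psi$, sending $c^*$ to $c$, and restrict to the fixed parts. Lemma~\ref{arrays} gives $\tp(c^*,\bar y)=\tp(c,\bar y)$.\done

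\begin{defn}
Let $W\subseteq R$ be small, and let $\theta\geq\chi$ be small and regular. A {\it $\theta$-germ over $W$} is a small $\Gamma$-model $\Psi\leq\U$ with the following property. For all tuples $c\in W$ and $a\in\Psi$ there is an array $y$ in $N$, of length $\theta$, such that $(c,y)$ is uniform and $\tp(c,\bar y)=\tp(c,\gamma a)$ for some $\gamma\in\Gamma$. A {\it germ} is a $\chi$-germ. We put
$$\rk_N(c)=\min\{\rk(\tp(c/\Psi)):\Psi\mbox{ is a germ over }c\}.$$
A {\it witness} for $c$ is a uniform array $y$ in $N$ such that $\tp(c/\bar y)$ is isolating of rank $\rk_N(c)$.
\end{defn}

The element $\gamma$ only moves the support of $a$ to $\{1,\dots,n\}$, and we suppress it. Every $\theta$-germ is a germ.

There are $\theta$-germs over $W$ containing any given small $A\subseteq N$. To find one, let a small dense $L_0$ support $W\cup A$, and extract indiscernibles from $N$ in $(R,L,N)$ over $L_0$. This gives $\Psi\leq\M[L']$ as the interpretation of $N$. Then embed $\M[\Q+L']$ into $\U$ over $\M[\Q+L_0]$. Witnesses exist by Proposition~\ref{quasi}, applied to a germ that attains the minimum.

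\begin{lemma}\label{based}
For each tuple $c\in R$ there is a type $d_c$ over $\U$, of rank $\rk_N(c)$, such that:
\begin{enumerate}
\item If a germ $\Psi$ over $c$ contains a witness for $c$, then $d_c$ is the free extension of $\tp(c/\Psi)$.
\item If $c$ is a single element, then $N$ realizes $d_c\restr B$ for every small $B\subseteq\U$.
\end{enumerate}
\end{lemma}

\pf Suppose that $\Psi$ contains a witness $y$. The free extension of $\tp(c/\Psi)$ to $\U_y$ has rank at least $\rk_N(c)$, and by Lemma~\ref{limit} it contains $\tp(c/\bar y)$. By quasi-unique extension it is the only such type, it has rank exactly $\rk_N(c)$, and it is realized by instances of $\bar y$. Thus its restriction to $\U$ is determined by $y$ alone, and also by $\Psi$ alone. Any two witnesses lie in a common germ, so (1) follows.

For (2), we may take $B=\M[\Q+L_0]$. Choose $\theta>|L_0|+\chi$ small and regular. A $\theta$-germ containing a witness attains the rank $\rk_N(c)$, so it supplies a witness $y$ of length $\theta$. Now $d_c$ is realized by an instance of an entry of $\bar y$. Since $c$ is fixed by $\Gamma$, this instance is taken at fixed points. Its support therefore has the same order type over $\Q+L_0$ as the support of the corresponding entry of $y(\bar i)$, for all $\bar i$ in a tail of $\theta$. Those entries lie in $N$ and realize $d_c\restr B$.\done

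Part (2) moves one element into $N$. To move an independent set, we use a version of Shelah's reduced triples \cite{shbook}. All the $\Gamma$-models below are small submodels of $\U$.

\begin{lemma}\label{dom}
Given a $\Gamma$-model $B$ and a tuple $z$, there are $B\leq B^\circ\leq B'$, all of size $|B|$, such that $z\in B'$, $z$ is free from $B^\circ$ over $B$, and every tuple that is free from $z$ over $B^\circ$ is free from $B'$ over $B^\circ$.
\end{lemma}

\pf Call an extension of $B$ of size $|B|$ {\it admissible} if $z$ is free from it over $B$. Unions of chains of at most $|B|$ admissible models are admissible. For a tuple $x$, any admissible model has an admissible extension over which the rank of $x$ is as small as possible. Do this in turn for all tuples of a model containing $B\cup z$, enlarge that model to contain the result, and repeat $\omega$ times. We obtain $B^\circ\leq B'$ such that each $x\in B'$ is free over $B^\circ$ from every admissible extension of $B^\circ$.

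Suppose that $w$ is free from $z$ over $B^\circ$. By symmetry, $z$ is free from $w$. Take any $\Gamma$-model of size $|B|$ containing $B^\circ\cup w$, and a realization $z'$ of the free extension of $\tp(z/B^\circ)$ to it. An automorphism over $B^\circ\cup w$ taking $z'$ to $z$ makes this model admissible. So every $x\in B'$ is free from $w$ over $B^\circ$, and symmetry finishes the proof.\done

\begin{prop}[Descent of Rank]\label{descent}
Let $W\subseteq R$ and $A\subseteq N$ be small. There is an automorphism $g$ over $A$ such that, for each element $c\in W$, either $gc\in N$ or $\rk_N(gc)<\rk_N(c)$.
\end{prop}

\pf Let $\Psi$ be a germ over $W$ containing witnesses for all tuples of $W$. For each pair of tuples from $W$ and $\Psi$, choose an array as in the definition of a germ. Let $B$ be a germ over $W$ that contains $A$, the witnesses, and all these arrays. For each tuple $w\in W$, the type $d_w$ is the free extension of both $\tp(w/\Psi)$ and $\tp(w/B)$.

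Well-order $W$, and put an element into $Z$ if it is free over $B$ from the earlier members of $Z$. Enumerate $Z$ increasingly as $(z_\xi)$. By induction on length, each finite subsequence has the type over $B$ of a sequence of realizations taken in successive substitutions. Hence every tuple of members after $z_\xi$ is free from $z_\xi$ over $B$.

\medskip
Step 1: a chain through $Z$. We build a continuous chain $B_\xi\leq B_\xi^\circ\leq B_{\xi+1}$ of models of size $|B|$, with $B_0=B$ and $z_\xi\in B_{\xi+1}$, such that every tuple from $\{z_\eta:\eta\geq\xi\}$ is free from $B_\xi^\circ$ over $B$. (We take $|B|\geq|W|$.) Freeness is preserved at limits, so suppose that these tuples are free from $B_\xi$.

Apply Lemma~\ref{dom} to $B_\xi$ and $z_\xi$, obtaining $B^\circ\leq B'$. Let $V$ be a $\Gamma$-model containing $B_\xi\cup Z$. Embed $B^\circ$ into some $B_\xi[P]$ over $B_\xi$, and embed $V[P]$ into $\U$ over $V$. This produces a copy of $B^\circ$ that is free from $V$ over $B_\xi$. By symmetry, the tuples of $V$ are free from it. In particular, $z_\xi$ has the same type over both copies. After an automorphism over $B_\xi\cup z_\xi$, we may therefore assume that $B^\circ$ is this copy.

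A tuple $w$ of later members is free from $z_\xi$ over $B$, and $(z_\xi,w)$ is free from $B^\circ$. So $w$ is free from $z_\xi$ over $B^\circ$, and hence from $B'$. Put $B_\xi^\circ=B^\circ$ and $B_{\xi+1}=B'$.

\medskip
Step 2: moving $Z$ into $N$. Define an embedding $g$ along the chain, starting with the identity on $B$. Given $g$ on $B_\xi$, extend it to $B_\xi^\circ$. The image of $\tp(z_\xi/B_\xi^\circ)$ is the free extension of $\tp(z_\xi/B)$, so it is a restriction of $d_{z_\xi}$. By Lemma~\ref{based}(2) it is realized in $N$. Send $z_\xi$ to such a realization, and extend $g$ to $B_{\xi+1}$. At the end, extend $g$ to an automorphism. It fixes $B$ and maps $Z$ into $N$.

\medskip
Step 3: the other ranks drop. Let $c\in W\setminus Z$. Then $c$ is not free over $B$ from some tuple $z\in Z$. Since $d_{cz}$ is a free extension from both $B$ and $\Psi$, the same is true over $\Psi$. So there is a tuple $a\in\Psi$ such that $\tp(c/a)$ is isolating of rank $\rk_N(c)$, while $\varphi=\tp(c/az)$ does not belong to $d_c$. The unique type of rank $\rk_N(c)$ containing a copy of $\tp(c/a)$ is realized by specified instances of the copy of $a$. By substitution invariance, it cannot contain a copy of $\varphi$ extending that copy of $\tp(c/a)$. Hence every type over a $\Gamma$-model that contains a copy of $\varphi$ has rank less than $\rk_N(c)$.

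The model $B$ contains an array $y$ in $N$ with $\tp(c,z,\bar y)=\tp(c,z,a)$. Since $g$ fixes $y$, this is also $\tp(gc,gz,\bar y)$. The array $(y,gz)$ lies in $N$ and is uniform on a tail. Take a germ over $gc$ that contains it. By Lemma~\ref{limit}, a free extension of the type of $gc$ over this germ contains a copy of $\varphi$. So $\rk_N(gc)<\rk_N(c)$.\done

\begin{cor}\label{sat}
If $W\leq R$ is small and $A\subseteq W\cap N$, then $W$ embeds into $N$ over $A$.
\end{cor}

\pf Apply Proposition~\ref{descent} $\omega$ times. At each stage, apply it to the current image of $W$, and fix all the elements of that image that already lie in $N$. Ranks are ordinals, so each element of $W$ enters $N$ after finitely many stages and never moves again. The pointwise limit is an embedding of $W$ into $N$.\done

\begin{thm}\label{main}
Let $\psi$ be a sentence of $\lwow$ that is categorical in some cardinal $\mu\geq\hanf$. Then $\psi$ is categorical in every cardinal $\lambda=\beth_\lambda$ of cofinality $\omega$.
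\end{thm}

\pf The model $F[\Q\cdot\lambda]$ has size $\lambda$. Let $N$ and $N'$ be two models of size $\lambda$. By Corollary~\ref{embed}, we may assume that both lie in $R$.

Suppose that an automorphism $g$ maps a small $A\subseteq N$ into $N'$, and let $A\subseteq A'\subseteq N$ with $A'$ small and infinite. Choose a small $W\leq R$ containing $g[A']$, of size at least $\beth_{(2^{|A'|})^+}$. By Corollary~\ref{sat}, applied to $N'$, there is an embedding $e:W\to N'$ over $g[A]$. By Lemma~\ref{pin}, $eg\restr A'$ is again the restriction of an automorphism.

The same holds with $N$ and $N'$ exchanged. Since $\lambda$ has cofinality $\omega$, a back and forth of length $\omega$ gives $N\cong N'$.\done

There is a proper class of such $\lambda$. The theorem of \cite{oai}, which we have not used until now, states that an AEC categorical in unboundedly many cardinals is categorical in all sufficiently large cardinals. Applying it to the models of $\psi$, ordered by $\leq$, we obtain:

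\begin{cor}\label{tail}
A sentence of $\lwow$ that is categorical in some cardinal $\geq\hanf$ is categorical in all sufficiently large cardinals.
\end{cor}

So the categoricity spectrum of a sentence either lies entirely below $\hanf$ or contains a tail. Compared with \cite{oai}, the unspecified threshold in the hypothesis has become the Hanf number. Compared with \cite{vasey}, we assume neither amalgamation nor cardinal arithmetic, but we treat only $\lwow$ and do not locate the beginning of the tail. Sections 2--4 extract indiscernibles only over countable sets. The beth fixed points enter in this last section, where we extract over arbitrary small sets. That is the step which would have to be improved to obtain the full conjecture.

\begin{thebibliography}{99}

\bibitem{esp} C. Esp\'indola, {\it A complete classification of categoricity spectra of accessible categories with directed colimits}, preprint, 2023.

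\bibitem{gv} R. Grossberg and M. VanDieren, {\it Categoricity from one successor cardinal in tame abstract elementary classes}, J. Math. Log. 6 (2006), 181--201.

\bibitem{ks} O. Kolman and S. Shelah, {\it Categoricity of theories in $L_{\kappa\omega}$, when $\kappa$ is a measurable cardinal. Part 1}, Fund. Math. 151 (1996), 209--240.

\bibitem{lieb} M. J. Lieberman, {\it Rank functions and partial stability spectra for tame abstract elementary classes}, arXiv preprint, 2009; Notre Dame J. Form. Log. 54 (2013).

\bibitem{ms} M. Makkai and S. Shelah, {\it Categoricity of theories in $L_{\kappa\omega}$, with $\kappa$ a compact cardinal}, Ann. Pure Appl. Logic 47 (1990), 41--97.

\bibitem{moore} J. C. Moore, {\it Homotopie des complexes mono\"idaux, I}, S\'eminaire Henri Cartan 7 (1954--55).

\bibitem{morley} M. Morley, {\it Omitting classes of elements}, in: The Theory of Models, North-Holland, 1965, 265--273.

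\bibitem{oai} OpenAI, {\it Eventual categoricity for abstract elementary classes}, preprint, September 2026, github.com/openai/math.

\bibitem{oaich} OpenAI, {\it A CH obstruction to a prescribed categoricity threshold}, preprint, September 2026, github.com/openai/math.

\bibitem{sh87} S. Shelah, {\it Classification theory for non-elementary classes I: the number of uncountable models of $\psi\in\lwow$. Parts A and B}, Israel J. Math. 46 (1983), 212--240 and 241--273.

\bibitem{sh460} S. Shelah, {\it The generalized continuum hypothesis revisited}, Israel J. Math. 116 (2000), 285--321.

\bibitem{shbook} S. Shelah, {\it Classification Theory for Abstract Elementary Classes}, College Publications, 2009.

\bibitem{sv} S. Shelah and S. Vasey, {\it Categoricity and multidimensional diagrams}, J. Eur. Math. Soc. 26 (2024), 2301--2372.

\bibitem{vasey} S. Vasey, {\it The categoricity spectrum of large abstract elementary classes}, Selecta Math. 25 (2019); arXiv:1805.04068.

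\end{thebibliography}
\end{document}
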